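\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hE}{\widehat{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\Tr}{Tr}

\title{Nested halfspace regression without smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Regression functions whose level sets are halfspaces include monotone single index models, binary quantile models, and probabilistic decision lists. Distribution-free polynomial-time methods for fitting them have required a Lipschitz bound or an ordering of the probabilities in the list. Here we ask what is possible with neither. We take from joint quantile regression the representation of noncrossing planes by monotone curves. On a ball, it yields a polynomial-time algorithm for every nested halfspace function under every design, and hence for single index models with an arbitrary monotone link. On a simplex, it generates probabilistic decision lists, whose learnability was left open by Kearns and Schapire (1994). We answer that question negatively. No efficient statistical query algorithm exists, and any polynomial-time algorithm would solve $N$-dimensional noisy parity in time $2^{O(N^{5/6}\log^2N)}$.
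\end{abstract}

\section{Introduction}

For a response in $[0,1]$, a standard semiparametric specification is the single index model $E(Y\mid X=x)=u(w^\top x)$, with an unknown nondecreasing link $u$. Its level sets are parallel halfspaces. Allowing their direction to change with the level gives the \emph{nested halfspace functions} of Kalai (2007).

The difficulty with these models is computational. Least squares needs no smoothness of the link (Balabdaoui et al., 2019), but the criterion is not convex. For an arbitrary design, polynomial-time algorithms are given by Kalai (2004), Kalai and Sastry (2009), and Kakade et al.\ (2011) for single index models, and by Kalai (2007) for nested halfspace functions on the unit ball. All have a cost that grows polynomially with a Lipschitz constant, so they give no guarantee for a jump or a very steep slope. Wang et al.\ (2025) allow discontinuous links, and even adversarial labels, but take the design to be Gaussian. For a halfspace with a constant noise rate, where the link is a single step, Blum et al.\ (1998) removed the corresponding margin condition.

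An older question concerns \emph{probabilistic decision lists}. Such a list examines Boolean literals in a fixed order, and the first true literal determines $P(Y=1\mid x)$. Kearns and Schapire (1994) learn these lists when the distance of the successive probabilities from some constant is nonincreasing, and leave the general case open. Aiello and Mihail (1991) treat the uniform design, and Kalai (2007) treats trees with ordered leaf values. The closest lower bounds we know concern noise rates chosen separately at each point (Diakonikolas et al., 2022), and do not apply to a correctly specified list. To our knowledge, both the Lipschitz question and the list question have remained unresolved.

Noncrossing planes are also the subject of joint quantile regression. Following Tokdar and Kadane (2012), Castillo-Mateo et al.\ (2023) show that quantile lines over $x\in[0,1]$ do not cross exactly when
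\begin{equation}\label{eq:source}
Q(\tau\mid x)=x\,\eta_1(\tau)+(1-x)\,\eta_2(\tau)
\end{equation}
for two monotone curves. Yang and Tokdar (2017) treat other convex domains. The feature of \eqref{eq:source} that we need is that the gap between any two planes is an affine function of one sign on the entire domain, including where there are no data.

Our contribution is to use this gap in place of a Lipschitz constant. Dividing the regressors by it creates a margin. On a ball, the unknown gap can be approximated by a member of a short list, and we obtain a polynomial-time algorithm with no smoothness or design condition (Theorem~\ref{thm:ball}). On a simplex, every vertex has its own monotone curve with its own scale. This freedom produces probabilistic decision lists, and we prove that they are hard to learn (Theorem~\ref{thm:hard}).

Section~\ref{sec:general} characterizes the model and reduces its fitting to a weaker task. Section~\ref{sec:ball} takes up the ball and Section~\ref{sec:simplex} the simplex. Section~\ref{sec:app} applies the algorithm to two familiar models, and Section~\ref{sec:summary} closes with what remains open.

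\section{The general convex case}\label{sec:general}

\subsection{The support of the regressors}

We observe IID examples $(X,Y)$, with $X$ in a convex set $\cX\subset\mathbb{R}^d$ and $Y\in[0,1]$. We assume $E(Y\mid X)=f(X)$ for a Borel function $f:\cX\to[0,1]$. Examples have rational coordinates, so that an algorithm can read them. Their law is otherwise arbitrary.

An algorithm \emph{learns} a class of regression functions if, for every such law with $f$ in the class, it returns with probability at least $1-\delta$ a function $h:\cX\to[0,1]$ with
\[
E\{h(X)-f(X)\}^2\le\varepsilon .
\]
The function $h$ need not belong to the class. The algorithm runs in \emph{polynomial time} if computing and evaluating $h$ take time polynomial in $d$, $1/\varepsilon$, $1/\delta$, and the bit length of the examples.

We write $\tilde x=(1,x^\top)^\top$ and $D=d+1$, and we let $\hE$ denote a sample average.

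\subsection{The model}

Call $f$ \emph{nested} on $\cX$ if $\{f\le t\}$ and $\{f>t\}$ are convex for every $t$. This includes the functions of Kalai (2007). Unlike a quantile plane, the affine function defining a level set has no natural scale. The following analogue of \eqref{eq:source} says that the scales can be chosen to make the family monotone. Finocchiaro and Frongillo (2018) use a related rescaling to construct convex losses.

\begin{theorem}\label{thm:char}
Let $\cX$ be compact and convex. Then $f$ is nested if and only if, for every finite $S\subset\cX$ and all $t_1<\dots<t_J$, there are affine functions with $a_1>\dots>a_J$ on all of $\cX$ such that, for $x\in S$,
\[
a_j(x)>0\ \text{ if } f(x)>t_j,\qquad a_j(x)<0\ \text{ if } f(x)\le t_j .
\]
\end{theorem}

\begin{proof}
For sufficiency, take $J=1$ and let $S$ consist of three collinear points.

For necessity, let $C$, $C_j^+$, and $C_j^-$ be the convex cones generated by the vectors $\tilde x$ with $x$ in $\cX$, $\{f>t_j\}$, and $\{f\le t_j\}$, respectively. Nestedness gives $C_j^+\cup C_j^-=C$ and $C_j^+\cap C_j^-=\{0\}$.

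We seek a tuple $(a_1,\dots,a_J)$ at which every member of a compact set of linear functionals is positive. If none exists, the convex hull of that set contains zero. Collecting the coefficient of each $a_j$ gives $z_j\in C$ and $u_j^\pm\in C_j^\pm$, not all zero, with $z_0=z_J=0$ and
\[
z_j+u_j^+=z_{j-1}+u_j^-,\qquad j=1,\dots,J .
\]
If $z_{j-1}\in C_j^-$, the right side is in $C_j^-$. Then $z_j\in C_j^-$, since otherwise the left side would be a nonzero element of $C_j^+$. The cones $C_j^-$ increase with $j$, so $z_j\in C_j^-$ for all $j$.

The same argument, run downward from $j=J$, gives $z_j\in C_{j+1}^+\subset C_j^+$ for $1\le j<J$. Hence every $z_j$ is zero. Then $u_j^+=u_j^-=0$, a contradiction.
\end{proof}

\subsubsection{Specification through monotone curves}\label{sec:curves}

Conversely, monotone curves generate nested functions. Let $\eta_1,\dots,\eta_d$ be nondecreasing and right continuous on $[0,1]$, with $\eta_j(1)\ge0$. For $x\in[0,\infty)^d$ put
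\begin{equation}\label{eq:root}
f(x)=\min\Big\{t\in[0,1]:\ \sum_{j=1}^d x_j\eta_j(t)\ge0\Big\}.
\end{equation}
This is the root that defines the conditional cdf under \eqref{eq:source}. Each set $\{f\le t\}$ is given by one linear inequality. So $f$ is nested on the simplex and on the cube $[0,1]^d$.

In particular, take $\eta_j(t)=2^{-j}$ for $t\ge c_j$ and $\eta_j(t)=-2^{-j}$ for $t<c_j$, where $c_j\in[0,1]$. At any positive multiple of a nonzero Boolean vector, the first nonzero term determines the sign of the sum in \eqref{eq:root}. Hence $f(x)=c_j$ for the first $j$ with $x_j>0$. This is a probabilistic decision list.

\subsection{Model fitting}

A \emph{weak learner} receives $\gamma,\delta\in(0,1)$ and $v\in[0,1]$. It uses $\mathrm{poly}(d,1/\gamma,\log(1/\delta))$ examples and polynomial time. It either passes or returns a set $A$ and a sign $\sigma$. With probability at least $1-\delta$, it does not pass when $E|f-v|\ge\gamma$, and any returned pair satisfies
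\begin{equation}\label{eq:weak}
\sigma E\{(f-v)\one_A\}\ge\kappa .
\end{equation}
Here $1/\kappa$ is a known integer, polynomial in $d$ and $1/\gamma$.

The next step is boosting over level sets, as in Kalai (2004) and H\'ebert-Johnson et al.\ (2018).

\begin{lemma}\label{lem:boost}
A class with a weak learner for every design is learnable in polynomial time from $\mathrm{poly}(d,1/\varepsilon,\log(1/\delta))$ examples.
\end{lemma}

\begin{proof}
Take $\gamma=\varepsilon/2$. Start from $h=0$ and keep the values of $h$ in $\{0,\kappa,\dots,1\}$. In each round, draw enough fresh examples that every level set $\{h=v\}$ of mass at least $\varepsilon\kappa/4$ receives the number required by the weak learner. Run the weak learner on every level set that receives this number. Conditioning on a level set changes the design but not $f$. A union bound lets us assume that all draws and calls succeed.

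When $(A,\sigma)$ is returned, replace $v$ on that level set by $v+\sigma\kappa\one_A$, truncated to $[0,1]$. By \eqref{eq:weak}, the conditional squared error falls by at least $2\kappa^2-\kappa^2=\kappa^2$. Thus $E(h-f)^2$ never increases.

If $E|h-f|>\varepsilon$, the level sets with conditional absolute error at least $\gamma$ have total mass at least $\varepsilon/2$. One of them has mass at least $\varepsilon\kappa/4$, so the round gains at least $\varepsilon\kappa^3/4$. Within $1+4/(\varepsilon\kappa^3)$ rounds we therefore reach $E(h-f)^2\le E|h-f|\le\varepsilon$.
\end{proof}

\section{The ball case}\label{sec:ball}

\begin{theorem}\label{thm:ball}
Nested functions on the closed unit ball of $\mathbb{R}^d$ are learnable in polynomial time. The number of examples is $\mathrm{poly}(d,1/\varepsilon,\log(1/\delta))$, whatever their bit length.
\end{theorem}

We construct a weak learner. Let $x_1,\dots,x_n$ be sample points, not all equal, and let $B$ be their total bit length.

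\subsection{The gap between two planes}

Put $e(x,x')=1-x^\top x'$, and let $e_0$ be the least positive value of $e(x_i,x_j)$. The \emph{candidate gaps} are the functions
\begin{equation}\label{eq:cand}
G(x)=e(x,x_i)+c,\qquad 1\le i\le n,\quad c\in\{e_0,2e_0,4e_0,\dots\}\cap(0,4].
\end{equation}
There are $O(nB)$ of them.

\begin{lemma}\label{lem:gap}
Let $g$ be affine and positive on the ball. After $g$ is multiplied by a positive constant, there are a candidate $G$ and a sample point $x^*$ with the following properties. We have $g\le2G$ at all sample points, and $G\le8g$ at all sample points different from $x^*$.
\end{lemma}

\begin{proof}
Rescale so that $g(x)=e(x,a)$ with $|a|<1$. The function $\sqrt e$ obeys the triangle inequality on the ball. To see this, extend three given points to unit vectors, using a different new coordinate for each. Then $2e$ is their squared distance.

Let $x^*$ minimize $g$ over the sample, and put $c_0=g(x^*)\in(0,2)$. For every sample point $x$,
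\[
e(x,x^*)\le4g(x),\qquad g(x)\le2e(x,x^*)+2c_0 .
\]
In \eqref{eq:cand}, take $x_i=x^*$ and the least $c\ge c_0$. Then $g\le2G$ and $c\le\max(2c_0,e_0)$. If $x\ne x^*$, then $e(x,x^*)>0$, so $e_0\le e(x,x^*)\le4g(x)$. Hence $c\le4g(x)$ and $G(x)\le8g(x)$.
\end{proof}

\subsection{Reweighting the sample}

Fix a rational $\gamma\in(0,1)$ and a candidate $G$. Put $z(x)=\tilde x/G(x)$, $z_i=z(x_i)$, and $\beta=16D/\gamma$. The vectors $z_i$ may lie on very different scales. We control them with the leverage-reducing weights of Cohen et al.\ (2015). These play the part of outlier removal in Blum et al.\ (1998) and of the Forster transform in Diakonikolas et al.\ (2021).

A feasible system of rational linear inequalities has a solution whose bit length is polynomial in that of the system (Schrijver, 1986, Chapter~10). So we can compute $\epsilon=2^{-\mathrm{poly}(B)}$ with the following property. Every feasible system of constraints $\pm\theta^\top z_i\ge b$, with $b\in\{1,0,-16\}$, has a solution with $\epsilon|\theta|^2\le1$.

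Start with weights $\omega_i=1$ and put
\[
\Sigma=\epsilon I+\sum_i\omega_iz_iz_i^\top,\qquad l_i=\omega_iz_i^\top\Sigma^{-1}z_i .
\]
While some $l_i$ exceeds $\beta/n$, halve $\omega_i$ and update $\Sigma$. Since $l_i\le\omega_i|z_i|^2/\epsilon$, this stops after polynomially many steps.

No step decreases any $z_i^\top\Sigma^{-1}z_i$. So an index whose weight has been halved has $l_i>\beta/(2n)$ from then on. As $\sum_il_i\le D$, the fraction of such indices is at most $2D/\beta=\gamma/8$.

With the final $\Sigma$, define
\[
\|\theta\|^2=\frac{\theta^\top\Sigma\theta}{n},\qquad
\omega(x)=\min\Big\{1,\frac{\beta}{n\,z(x)^\top\Sigma^{-1}z(x)}\Big\},\qquad
h_\theta(x)=\sqrt{\omega(x)}\;\theta^\top z(x).
\]
The Cauchy--Schwarz inequality and the bound $\omega(x_i)\ge\omega_i$ give
\begin{equation}\label{eq:bounds}
|h_\theta|\le\sqrt\beta\,\|\theta\|,\qquad \|\theta\|^2\le\epsilon|\theta|^2+\hE h_\theta^2 .
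\end{equation}

Compute a rational $\Sigma$-orthogonal basis $\theta_1,\dots,\theta_D$. List the sets $\{\pm h_{\theta_j}\ge r\}$, where $r$ runs over the positive sample values of $|h_{\theta_j}|$. Let $\mathcal{A}_\gamma$ be the union of these lists over all candidates $G$.

For $r>0$, the set $\{h_\theta\ge r\}$ is described by
\begin{equation}\label{eq:quad}
\theta^\top\tilde x>0,\qquad(\theta^\top\tilde x)^2\ge r^2G(x)^2,\qquad
\beta(\theta^\top\tilde x)^2\ge r^2n\,\tilde x^\top\Sigma^{-1}\tilde x .
\end{equation}
For the listed sets $r^2$ is rational. Hence $\mathcal{A}_\gamma$ is computed exactly in polynomial time.

\begin{lemma}\label{lem:emp}
Let $f$ be nested on the ball and put $\phi=f-\hE f$. If $\hE|\phi|\ge\gamma$, then some $A\in\mathcal{A}_\gamma$ satisfies
\[
|\hE(\phi\one_A)|\ge2^{-14}\gamma^2D^{-3/2}.
\]
\end{lemma}

\begin{proof}
Put $\alpha=\gamma/128$. Call a sample point \emph{middle} if $-\alpha<\phi\le\alpha$, and \emph{outer} otherwise. Apply Theorem~\ref{thm:char} at the levels $\hE f-\alpha$ and $\hE f+\alpha$, and set
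\[
g=a_1-a_2,\qquad w=a_1+a_2 .
\]
Then $g>0$ on the ball. At middle points, $|w|\le g$. At outer points, $w$ has the sign of $\phi$ and $|w|\ge g$.

Rescale $g$ and $w$ together, and take $G$ and $x^*$ from Lemma~\ref{lem:gap}. The coefficient vector $\theta$ of $8w$ satisfies three families of linear constraints:
\begin{itemize}
\item $|\theta^\top z_i|\le16$ at middle points;
\item $\operatorname{sign}\{\phi(x_i)\}\,\theta^\top z_i\ge0$ at outer points;
\item $\operatorname{sign}\{\phi(x_i)\}\,\theta^\top z_i\ge1$ at outer points different from $x^*$.
\end{itemize}
Replace $\theta$ by a solution of this system with $\epsilon|\theta|^2\le1$.

Let $H=\hE(|\phi h_\theta|\one_{\rm outer})$. The positive and negative parts of $\phi$ each have sample mean at least $\gamma/2$, and one of them vanishes at $x^*$. From that part, discard the middle points and the points whose weight was halved. On the remaining points $|h_\theta|\ge1$, so
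\[
H\ge\gamma/2-\alpha-\gamma/8\ge\gamma/4,\qquad
\hE(\phi h_\theta)\ge H-16\alpha\ge H/2 .
\]

Since $|\phi|\ge\alpha$ at outer points, \eqref{eq:bounds} also gives
\[
\|\theta\|^2\le257+\sqrt\beta\,\|\theta\|H/\alpha .
\]
If $\|\theta\|\ge23$, this implies $H/\|\theta\|\ge\alpha/(2\sqrt\beta)$. Otherwise $H/\|\theta\|\ge\gamma/92$. In both cases,
\[
\hE(\phi h_\theta)\ge\frac{\gamma\|\theta\|}{512\sqrt\beta}.
\]

Expand $\theta$ in the orthogonal basis. For some $j$, the function $h=h_{\theta_j}/\|\theta_j\|$ has $|\hE(\phi h)|\ge\gamma/(512\sqrt{\beta D})$. By \eqref{eq:bounds},
\[
h=\int_0^{\sqrt\beta}\big(\one\{h\ge r\}-\one\{-h\ge r\}\big)\,dr .
\]
So one of these sets has $|\hE(\phi\one_A)|\ge\gamma/(1024\beta\sqrt D)$, which is the stated bound. On the sample, it coincides with a listed set.
\end{proof}

\subsection{From the sample to the population}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
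Given $\gamma$ and $v$, put $\kappa=1/\lceil2^{19}D^2/\gamma^2\rceil$. Draw $n$ examples. Search the whole ball and the sets in $\mathcal{A}_{\gamma/2}$ for a set $A$ with $|\hE\{(Y-v)\one_A\}|\ge2\kappa$. Return it with the sign of this average, or pass if there is none. If all sample points are equal, only the whole ball is tried.

By \eqref{eq:quad}, each set considered is an intersection of three sets defined by quadratic inequalities. The class of all such sets has VC dimension $O(d^2)$. By the VC inequality, we can choose $n=\mathrm{poly}(d,1/\kappa,\log(1/\delta))$ so that the following holds with probability at least $1-\delta$. The averages
\[
\hE|f-v|,\qquad\hE\{(f-v)\one_A\},\qquad\hE\{(Y-v)\one_A\}
\]
are within $\kappa$ of their expectations, for all $A$ in the class. The last two have the same expectation, so any returned pair satisfies \eqref{eq:weak}.

Suppose $E|f-v|\ge\gamma$. To rule out a pass, it suffices to find a searched set with $|\hE\{(f-v)\one_A\}|\ge4\kappa$. If $|\hE(f-v)|\ge4\kappa$, the whole ball qualifies. Otherwise $\hE|\phi|\ge\gamma-5\kappa\ge\gamma/2$, and Lemma~\ref{lem:emp} gives a listed set with $|\hE(\phi\one_A)|\ge8\kappa$. That set qualifies.

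We thus have a weak learner, and Lemma~\ref{lem:boost} applies.
\end{proof}

\section{The simplex case}\label{sec:simplex}

In \emph{learning parity with noise} (LPN), a secret $s\in\mathbb{F}_2^N$ is to be recovered from independent pairs $(A,\langle A,s\rangle+e)$. Here $A$ is uniform and $e$ is an independent Bernoulli variable with a fixed rational mean $q\in(0,1/2)$. The number of pairs is unlimited. The best running time known to us is $2^{O(N/\log N)}$ (Blum et al., 2003).

A \emph{statistical query} algorithm (Kearns, 1998) sees no examples. It asks for expectations of $[-1,1]$-valued functions of $(X,Y)$, and receives them within a given tolerance.

\begin{theorem}\label{thm:hard}
For all large $N$ there are $d$ and $\varepsilon$, with $d,1/\varepsilon\le2^{O(N^{5/6}\log^2N)}$, for which the following hold for probabilistic decision lists on $d$ variables, with $\delta=1/10$.
\begin{enumerate}
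\item[(a)] Every statistical query algorithm that learns them to error $\varepsilon$, with tolerance at least $2^{-N/4}$, makes more than $2^{N/4}$ queries.
\item[(b)] Any polynomial-time algorithm for learning them yields a randomized algorithm for LPN with running time $2^{O(N^{5/6}\log^2N)}$.
\end{enumerate}
Both statements also hold for nested functions on the simplex or on the cube.
\end{theorem}

The proof has two ingredients. One is a signed measure whose sign is a decision list and whose low-order marginals nearly vanish. The other is a design under which this measure is exactly the signal of a probabilistic list, and which can be sampled from LPN data.

\subsection{An alternating signed measure}

Let $m\ge2$, $k=8m^2$, and $K\ge2$. Put $V=\{0,\dots,K-1\}^k$ and $\lev(v)=\max_iv_i$. The next construction uses the dual polynomial of \v{S}palek (2008), iterated in the manner of the lower bounds for alternating lists of Beigel (1994) and Thaler (2016). We reuse the same $k$ coordinates at every level, and we bound the mass of every point from below.

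\begin{lemma}\label{lem:signed}
There are rational-valued functions $t:V\to[1,7|V|]$ and $\psi:V\to\mathbb{R}$, computable in time polynomial in $|V|$, such that:
\begin{enumerate}
\item[(i)] $\sum_v\psi(v)g(v)=0$ whenever $g$ depends on fewer than $m$ coordinates;
\item[(ii)] $|\psi(v)-(-3/4)^{\lev(v)}t(v)|\le4(3/4)^K|V|$ for all $v$;
\item[(iii)] $t(0)=\psi(0)=1$ and $\sum_v|\psi(v)|\le31|V|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lagrange interpolation expresses the value at $0$ of a polynomial of degree less than $m$ through its values at the nodes $1$ and $8j^2$, $1\le j<m$. The weights sum to one, and the weight at $1$ is positive. The weight at $8j^2$ has modulus
\[
\frac{1}{8j^2-1}\cdot\frac{2\{(m-1)!\}^2}{(m-1-j)!\,(m-1+j)!}\le\frac{2}{7j^2}.
\]
These moduli sum to less than $1/2$.

Spread each weight uniformly over the subsets of $\{1,\dots,k\}$ whose size equals the node. This gives a signed measure $\nu^+-\nu^-$ on nonempty subsets, with total masses $\|\nu^-\|\le1/2$ and $\|\nu^+\|\le3/2$.

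For a measure $\mu$ on $V$, let $R_j^\pm\mu$ be the image of $\mu\otimes\nu^\pm$ when the coordinates in the chosen subset are overwritten by $j$. If $\mu$ is carried by levels below $j$, both images are carried by level $j$.

Write $\equiv$ for equality of all marginals on fewer than $m$ coordinates. Take a function of fewer than $m$ coordinates, overwrite a uniformly chosen subset of given size, and average. The result is a polynomial of degree less than $m$ in that size. Therefore
\begin{equation}\label{eq:overwrite}
\mu\equiv R_j^+\mu-R_j^-\mu .
\end{equation}

Let $u_j$ give mass $(3/4)^j$ to each point of level $j$. Put $\mu_0=\xi_0=u_0$ and, for $1\le j<K$,
\[
\mu_j=u_j+R_j^+\xi_{j-1},\qquad\xi_j=u_j+R_j^-\xi_{j-1}.
\]
Both are nonnegative measures on level $j$. Induction, using \eqref{eq:overwrite}, gives
\[
\sum_{i\le j}(-1)^i\mu_i\equiv(-1)^j\xi_j,\qquad
\|\xi_j\|\le3(3/4)^j|V|,\qquad\|\mu_j\|\le7(3/4)^j|V| .
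\]
Take $t=(4/3)^j\mu_j$ on level $j$, and $\psi=\sum_{j<K}(-1)^j\mu_j-(-1)^{K-1}\xi_{K-1}$. The last display gives (i)--(iii) and the upper bound on $t$, while $\mu_j\ge u_j$ gives $t\ge1$.
\end{proof}

\subsection{Modeling the hidden bits}

Set $m=\lfloor N^{1/6}\rfloor$, $\ell=\lceil N/m\rceil$, and $\rho=1-2q$. Let $K=2^b$ be a power of two in $[N^2,2N^2]$. Put $r=kb=O(m^2\log N)$, and identify $V$ with $\{0,1\}^r$, arranged in $k$ blocks of $b$ bits. Choose $L=O(r)$ so that
\begin{equation}\label{eq:zeta}
\zeta=\Big(\frac{1-\rho}{1+\rho}\Big)^L\quad\text{satisfies}\quad(1+\zeta)^r-1\le\frac{2^{-r}}{30}.
\end{equation}

\subsubsection{Probes and noisy constraints}

Encoding a secret so that dense equations become sparse ones is an idea of Bangachev et al.\ (2025). We use a Reed--Solomon version.

Pad the LPN problem to dimension $m\ell$ and add a known random vector to the secret. The secret is then uniform. Regard it as a polynomial $s$ of degree less than $m$ over $\mathbb{F}=\mathbb{F}_{2^\ell}$, and fix distinct $\alpha_1,\dots,\alpha_k\in\mathbb{F}$. Call $s$ \emph{good} if no $s(\alpha_i)$ is zero. This has probability at least $1-k2^{-\ell}=1-o(1)$, and we assume it from now on.

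A \emph{probe} in block $i$ is an element $a\in\mathbb{F}$. Its \emph{hidden bit} is $\Tr\{a\,s(\alpha_i)\}$, where $\Tr$ is the trace to $\mathbb{F}_2$. One example is built from two kinds of probes.
\begin{itemize}
\item There are $r$ \emph{main} probes, $b$ in each block. Their hidden bits form a point $v\in V$.
\item For each main probe there are $L$ groups of \emph{auxiliary} probes. A group has one probe in each of the blocks $1,\dots,m$.
\end{itemize}
Let $\mathcal{C}$ be the event that all $mrL$ auxiliary bits are zero. For a set $T$ of probes, let $\chi_T$ be $-1$ raised to the sum of their hidden bits. Independent uniform probes have independent uniform hidden bits. All densities below are relative to the uniform law.

Suppose $T$ contains $m$ undrawn probes in distinct blocks, and its other probes have been drawn. We can \emph{impose} a sign $\sigma$ on $T$ as follows.

Take an LPN pair $(A,c)$. A polynomial of degree less than $m$ corresponds bijectively to its values at $m$ points, and the trace pairing is nondegenerate. So there is exactly one choice of the $m$ probes for which the sum of the hidden bits in $T$ equals $\langle A,s\rangle$ identically in $s$. It is found by linear algebra, and it is uniformly distributed. Accept it if $(-1)^c=\sigma$, and otherwise try again.

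Given the probes, acceptance has probability $(1+\rho\sigma\chi_T)/2$, which averages to $1/2$. Hence the accepted probes have conditional density
\begin{equation}\label{eq:impose}
1+\rho\sigma\chi_T .
\end{equation}

\subsubsection{Two samplers}

Both samplers first draw a uniform sign $y$. The response is $Y=(1+y)/2$.

For the first sampler, expand $\psi=\sum_T\hat\psi(T)\chi_T$ over sets of main probes. By Lemma~\ref{lem:signed}, only sets meeting at least $m$ blocks occur, and $\Lambda=\sum_T|\hat\psi(T)|$ lies in $[1,31\cdot2^r]$.

Choose $T$ with probability $|\hat\psi(T)|/\Lambda$, and choose a uniformly random set $T'$ of auxiliary probes. Draw all probes uniformly, except for $m$ probes of $T$ in distinct blocks. Impose $y\operatorname{sign}\hat\psi(T)$ on $T\cup T'$. The average of $\chi_{T'}$ over $T'$ is $\one_{\mathcal C}$. So the joint density of $y$ and the probes is
\begin{equation}\label{eq:first}
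1+\frac{\rho}{\Lambda}\,y\,\psi(v)\one_{\mathcal C}.
\end{equation}

The second sampler shapes the design. Let $Z$ be the matrix indexed by $V$ with entries $\zeta^{\operatorname{dist}(v,v^*)}$, where $\operatorname{dist}$ is the Hamming distance on $\{0,1\}^r$. Solve $Z\pi=t-1/2$.

By \eqref{eq:zeta}, the matrix $Z^{-1}-I$ has absolute row sums at most $2^{-r}/29$. Thus every entry of $\pi$ is within $7/29$ of $t-1/2$. In particular, $0<\pi\le7\cdot2^r$.

Choose $v^*$ with probability proportional to $\pi(v^*)$, and draw the main probes uniformly. For each main probe $j$ and each of its auxiliary groups, impose $(-1)^{v_j^*}$ on the set formed by $j$ and that group.

Given $v^*$, the density is a product of $rL$ factors of the form \eqref{eq:impose}. On $\mathcal{C}$ this product equals $(1+\rho)^{rL}\zeta^{\operatorname{dist}(v,v^*)}$. So the second sampler has a density that does not involve $y$, and on $\mathcal{C}$ it equals
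\begin{equation}\label{eq:second}
\frac{t(v)-1/2}{W},\qquad W=(1+\rho)^{-rL}\sum_{v^*}\pi(v^*).
\end{equation}

\subsection{Likelihood evaluation}

Use the first sampler with probability $\lambda=1/(1+2W)$, and the second otherwise. Let $p_s$ be the resulting density. Off $\mathcal{C}$ it does not involve $y$. On $\mathcal{C}$, \eqref{eq:first} and \eqref{eq:second} give
\begin{equation}\label{eq:lik}
p_s=2\lambda t(v)\Big\{1+y\,\frac{\rho\,\psi(v)}{2\Lambda t(v)}\Big\}.
\end{equation}
Define
\[
c_K=\frac12,\qquad c_j=\frac12+\frac{\rho}{4\Lambda}\Big(-\frac34\Big)^j\quad(0\le j<K).
\]
Given the probes, the probability that $Y=1$ is $c_K$ off $\mathcal{C}$. By Lemma~\ref{lem:signed}(ii), it is within $2^r(3/4)^K$ of $c_{\lev(v)}$ on $\mathcal{C}$.

We now define Boolean regressors that can be computed without knowing $s$. For a block $i$ and a guess $u\in\mathbb{F}$, compute the bits $\Tr(au)$ of all probes $a$ in that block. Let $j(i,u)=K$ if some auxiliary bit is one. Otherwise let $j(i,u)$ be the integer formed by the $b$ main bits. Put
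\[
X_{i,u,j}=\one\{j(i,u)=j\},\qquad d=k2^\ell(K+1).
\]

Let $f_s$ be the list that examines the variables $X_{i,s(\alpha_i),j}$ in decreasing order of $j$, and returns $c_j$ at the first true one. Then $f_s=c_K$ off $\mathcal{C}$, and $f_s=c_{\lev(v)}$ on $\mathcal{C}$.

Let $P_s$ be the law of $(X,Y)$ with the simulated design and with $P(Y=1\mid X)=f_s(X)$ exactly. A simulated example has total variation distance from $P_s$ at most
\begin{equation}\label{eq:tv}
2^r(3/4)^K=2^{-\Omega(N^2)} .
\end{equation}

By \eqref{eq:lik}, the event $\mathcal{C}\cap\{v=0\}$ has probability $2\lambda2^{-r-mrL}$. Define $\varepsilon$ by
\[
4\varepsilon=2\lambda\,2^{-r-mrL}\Big(\frac{\rho}{4\Lambda}\Big)^2 .
\]
Then $E(f_s-1/2)^2\ge4\varepsilon$. Since $\lambda\ge2^{-O(r)}$, we have $1/\varepsilon=2^{O(mr^2)}$. Both $d$ and $1/\varepsilon$ are therefore at most $2^{O(N^{5/6}\log^2N)}$.

If $E(h-f_s)^2\le\varepsilon$, then under $P_s$,
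\begin{equation}\label{eq:risk}
E(Y-h)^2=\tfrac14-E(f_s-\tfrac12)^2+E(h-f_s)^2\le\tfrac14-3\varepsilon .
\end{equation}
For comparison, let $P_\circ$ be the law of $(X,Y)$ when $y$ and all probes are independent and uniform. Under $P_\circ$, every $h$ has $E(Y-h)^2\ge1/4$.

\subsection{The lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
For (a), we use the orthogonality argument of Blum et al.\ (1994). The function $p_s-1$ is a linear combination of terms $\chi_T$ and $y\chi_T$ in which $T$ meets at least $m$ blocks. For the second sampler this holds because each nonconstant term contains a whole auxiliary group.

As a function of the probes, $\chi_T$ is an additive character. Its frequency is $s(\alpha_i)$ at each probe of $T$ in block $i$, and zero elsewhere. If two good secrets give the same character, they agree at $m$ points and so are equal. Thus the functions $p_s-1$ are orthogonal. Also $E(p_s-1)^2\le\max p_s\le2^{rL}=2^{o(N)}$, with the expectation under the uniform law.

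Fix a query. By Bessel's inequality, its expectations under $p_s$ and $P_\circ$ differ by more than $2^{-N/4-1}$ for at most $2^{N/2+o(N)}$ good secrets. For the other good secrets, \eqref{eq:tv} shows that its $P_\circ$-expectation is a valid answer under $P_s$.

Fix the random choices of an algorithm making at most $2^{N/4}$ queries, and answer according to $P_\circ$. Treat $(Y-h)^2$, for the output $h$, as one more query. There are at least $2^{N-1}$ good secrets, and all these answers are valid for all but $2^{3N/4+o(N)}$ of them. For those secrets the risk of $h$ is at least $1/4-2^{-N/4}>1/4-3\varepsilon$, so $h$ fails by \eqref{eq:risk}. Averaging over the random choices gives a secret on which the algorithm fails with probability $1-o(1)$.

For (b), run the learner on simulated examples, stopping it at its time bound. Estimate $E(Y-h)^2$ within $\varepsilon$, with probability $0.9$, from $O(\varepsilon^{-2})$ further examples. Accept if the estimate is below $1/4-3\varepsilon/2$. The number of examples and the expected running time are $2^{O(N^{5/6}\log^2N)}$.

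For genuine LPN input, \eqref{eq:tv} and \eqref{eq:risk} show that we accept with probability at least $0.8-o(1)$. Suppose instead that the LPN labels are independent uniform bits. Imposing a sign then leaves the probes uniform, so the simulated law is $P_\circ$. We accept with probability at most $0.1$.

Repeating this test recovers the secret. To find its $i$th bit, add an independent uniform bit to the $i$th coordinate of every $A$. The input remains genuine if that secret bit is zero, and its labels become uniform if the bit is one.

Finally, every simulated $X$ has exactly $k2^\ell$ ones. So $X$ lies in the cube and $X/(k2^\ell)$ lies in the simplex. Append the unused variables to the list $f_s$. By Section~\ref{sec:curves}, it then extends to a nested function on either domain.
\end{proof}

\section{Application to index and quantile models}\label{sec:app}

\subsection{The single index case}

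\begin{corollary}
The functions $u(w^\top x)$, with $w\in\mathbb{R}^d$ and $u:\mathbb{R}\to[0,1]$ nondecreasing, are learnable in polynomial time under every design on $\mathbb{Q}^d$.
\end{corollary}

\begin{proof}
Such a function is nested on every ball. The weak learner first divides its sample points by an integer exceeding their largest norm. It defines its sets on all of $\mathbb{R}^d$ by \eqref{eq:quad}, and uses $\mathbb{R}^d$ in place of the whole ball. These sets belong to the same VC class, so the proof of Theorem~\ref{thm:ball} is unchanged.
\end{proof}

No bound on $w$, continuity of $u$, or moment of $X$ is needed. For instance, consider a halfspace whose labels are flipped with probability at most $1/2$, this probability being any nonincreasing function of the distance to the boundary. Thresholding $h$ at $1/2$ classifies within $2\sqrt\varepsilon$ of the Bayes error, with no margin condition.

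\subsection{The binary quantile case}

Let $Y^*=Q(U\mid X)$, where $U$ is uniform and independent of $X$. Suppose that $Q(\tau\mid x)=\theta_0(\tau)+x^\top\theta_1(\tau)$ is nondecreasing in $\tau$ for every $x$ in the ball. Only $Y=\one\{Y^*\le0\}$ is observed, as in binary quantile regression (Kordas, 2006).

For $t\in[0,1)$,
\[
\{f>t\}=\bigcup_{\tau>t}\{x:Q(\tau\mid x)\le0\}.
\]
This is a union of nested convex sets, and its complement is an intersection of convex sets. So $f$ is nested, and Theorem~\ref{thm:ball} estimates the choice probabilities in polynomial time. The coefficient curves may be discontinuous.

\section{Summary and future work}\label{sec:summary}

We have shown that, without smoothness, the tractability of nested halfspace regression depends on the domain over which the planes do not cross. On a ball, the gap between two planes is described on the sample by one data point and one scale, and polynomial time suffices. On a simplex or a cube, the class contains probabilistic decision lists, and these are hard. The lower bound is unconditional for statistical query algorithms. For general algorithms it rests on the hardness of LPN.

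Several questions remain. The polynomial in Theorem~\ref{thm:ball} has high degree, and the fitted function need not itself be nested. Theorem~\ref{thm:hard} uses an accuracy $\varepsilon$ that shrinks with $d$. It does not exclude a polynomial-time algorithm for each fixed $\varepsilon$, or a quasipolynomial-time algorithm in general. It would also be useful to know which other convex domains admit a short list of candidate gaps.

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Aiello, W., and Mihail, M. (1991). Learning the Fourier spectrum of probabilistic lists and trees. \emph{SODA}.

Balabdaoui, F., Durot, C., and Jankowski, H. (2019). Least squares estimation in the monotone single index model. \emph{Bernoulli} 25.

Bangachev, K., Bresler, G., Tiegel, S., and Vaikuntanathan, V. (2025). Near-optimal time-sparsity trade-offs for solving noisy linear equations. \emph{STOC}.

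Beigel, R. (1994). Perceptrons, PP, and the polynomial hierarchy. \emph{Computational Complexity} 4.

Blum, A., Frieze, A., Kannan, R., and Vempala, S. (1998). A polynomial-time algorithm for learning noisy linear threshold functions. \emph{Algorithmica} 22.

Blum, A., Furst, M., Jackson, J., Kearns, M., Mansour, Y., and Rudich, S. (1994). Weakly learning DNF and characterizing statistical query learning using Fourier analysis. \emph{STOC}.

Blum, A., Kalai, A., and Wasserman, H. (2003). Noise-tolerant learning, the parity problem, and the statistical query model. \emph{Journal of the ACM} 50.

Castillo-Mateo, J., Gelfand, A.E., As\'in, J., Cebri\'an, A.C., and Abaurrea, J. (2023). Bayesian joint quantile autoregression. arXiv:2305.19080.

Cohen, M.B., Lee, Y.T., Musco, C., Musco, C., Peng, R., and Sidford, A. (2015). Uniform sampling for matrix approximation. \emph{ITCS}.

Diakonikolas, I., Kane, D.M., Manurangsi, P., and Ren, L. (2022). Cryptographic hardness of learning halfspaces with Massart noise. \emph{NeurIPS}.

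Diakonikolas, I., Kane, D.M., and Tzamos, C. (2021). Forster decomposition and learning halfspaces with noise. \emph{NeurIPS}.

Finocchiaro, J., and Frongillo, R. (2018). Convex elicitation of continuous properties. \emph{NeurIPS}.

H\'ebert-Johnson, \'U., Kim, M.P., Reingold, O., and Rothblum, G.N. (2018). Multicalibration: calibration for the (computationally-identifiable) masses. \emph{ICML}.

Kakade, S.M., Kalai, A.T., Kanade, V., and Shamir, O. (2011). Efficient learning of generalized linear and single index models with isotonic regression. \emph{NeurIPS}.

Kalai, A.T. (2004). Learning monotonic linear functions. \emph{COLT}.

Kalai, A.T. (2007). Learning nested halfspaces and uphill decision trees. \emph{COLT}.

Kalai, A.T., and Sastry, R. (2009). The Isotron algorithm: high-dimensional isotonic regression. \emph{COLT}.

Kearns, M. (1998). Efficient noise-tolerant learning from statistical queries. \emph{Journal of the ACM} 45.

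Kearns, M.J., and Schapire, R.E. (1994). Efficient distribution-free learning of probabilistic concepts. \emph{Journal of Computer and System Sciences} 48.

Kordas, G. (2006). Smoothed binary regression quantiles. \emph{Journal of Applied Econometrics} 21.

Schrijver, A. (1986). \emph{Theory of Linear and Integer Programming}. Wiley.

\v{S}palek, R. (2008). A dual polynomial for OR. arXiv:0803.4516.

Thaler, J. (2016). Lower bounds for the approximate degree of block-composed functions. \emph{ICALP}.

Tokdar, S.T., and Kadane, J.B. (2012). Simultaneous linear quantile regression: a semiparametric Bayesian approach. \emph{Bayesian Analysis} 7.

Wang, P., Zarifis, N., Diakonikolas, I., and Diakonikolas, J. (2025). Robustly learning monotone single-index models. \emph{NeurIPS}.

Yang, Y., and Tokdar, S.T. (2017). Joint estimation of quantile planes over arbitrary predictor spaces. \emph{Journal of the American Statistical Association} 112.
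\par}

\end{document}
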